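\documentclass[12pt,leqno]{amsart}
\usepackage[text={6.5truein,9truein},centering]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\newtheorem{definitions}[para]{Definitions}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\newtheorem{claim}[equation]{}
\numberwithin{equation}{para}
\newtheorem*{mainThm}{Theorem \ref{main}}
\newtheorem*{formulaCor}{Corollary \ref{formula}}
\newtheorem*{transferThm}{Theorem \ref{transfer}}
\newtheorem*{thriftyThm}{Theorem \ref{thrifty}}

\newcommand{\cut}{\,\backslash\backslash\,}
\newcommand\chibar{\bar\chi}
\newcommand\HH{{\mathbb H}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\calp{{\mathcal P}}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
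\DeclareMathOperator{\kish}{kish}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\newcommand\mainstatement{Let $M$ be a closed, orientable hyperbolic
$3$-manifold, and let $\epsilon>0$. Then some connected finite cover
$M'$ of $M$ contains a closed incompressible surface $S$, with principal
curvatures at most $\epsilon$ in absolute value, such that every
component of $M'\cut S$ is acylindrical and
$$v_8\,\chibar(\kish(M'\cut S))\ge(1-\epsilon)\vol M'.$$}

\newcommand\formulastatement{For every closed, orientable hyperbolic
$3$-manifold $M$ we have
$$\vol M=v_8\cdot\sup\frac{\chibar(\kish(M'\cut S))}{\deg(M'\to M)},$$
where $M'$ ranges over the connected finite covers of $M$, and $S$ over
the closed incompressible surfaces in $M'$.}

\newcommand\transferstatement{Let $M$ and $N$ be closed, orientable
hyperbolic $3$-manifolds, let $T\subset N$ be a non-empty closed embedded
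totally geodesic surface, and let $0<\epsilon<1$. Then some connected
finite cover $M'$ of $M$ contains a closed incompressible surface $S$,
with principal curvatures at most $\epsilon$ in absolute value, such that
every component of $M'\cut S$ is acylindrical and
$$\frac{\chibar(S)}{\vol M'}\ge(1-\epsilon)\frac{\chibar(T)}{\vol N}.$$}

\newcommand\thriftystatement{Let $X$ be a compact, connected,
non-positively curved cube complex whose fundamental group is
word-hyperbolic. There is a constant $c$ with the following property. If
$Y$ is compact and $Y\to X$ is a local isometry, then for some $d\ge1$ a
$d$-sheeted cover of $Y$ embeds, over $X$, in a finite cover $X'$ of $X$
with
$$|X'|\le d\,(|Y|+c\,|\partial Y|).$$}

\begin{document}

\title{Incompressible surfaces, kishkes and hyperbolic volume in finite
covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
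We show that the volume of every closed, orientable hyperbolic
$3$-manifold $M$ is equal to $v_8$ times the supremum of
$-\chi(\kish(M'\cut S))/\deg(M'\to M)$, taken over all finite covers $M'$
of $M$ and all closed incompressible surfaces $S\subset M'$. Here $v_8$ is
the volume of the regular ideal octahedron. Thus the volume bound of
Agol-Storm-Thurston and Miyamoto is asymptotically an equality in every
commensurability class. The surfaces may be taken to be acylindrical and
nearly totally geodesic. The proof involves a new form of subgroup
separability for cubulated hyperbolic groups, in which the cost of
completing a convex immersion to a covering is linear in the size of its
boundary.
\end{abstract}

\maketitle

\section{Introduction}

For a closed surface $S$ in a closed $3$-manifold $M$, we write $M\cut S$
for the compact manifold that results from splitting $M$ along $S$.
Surfaces are not required to be connected. We write $\chibar$ for the
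negative of the Euler characteristic.

The question behind this paper is how much of the volume of a hyperbolic
$3$-manifold can be seen in the topology of its incompressible surfaces.
Culler, DeBlois and Shalen \cite{CDS} measured the complexity of $M\cut S$
by the Euler characteristic of its kishkes, and used this number to bound
volumes from below. We shall show that when finite covers are taken into
account, the same number determines the volume exactly.

\begin{definitions}
A closed orientable surface embedded in an orientable $3$-manifold is
{\it incompressible} if each of its components is $\pi_1$-injective and
none is a sphere. Let $S$ be such a surface in a closed, orientable
hyperbolic $3$-manifold $M$. The characteristic submanifold of $M\cut S$
consists of $I$-bundles and solid tori. Following \cite{CDS}, we denote by
$\kish(M\cut S)$ the union of those components of the closure of its
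complement which have negative Euler characteristic. (These are the
``guts'' of \cite{AST}.) A component of $M\cut S$ is {\it acylindrical} if
it contains no essential annulus. If all the components are acylindrical,
then $\kish(M\cut S)=M\cut S$, and so $\chibar(\kish(M\cut S))=\chibar(S)$.
\end{definitions}

\begin{para}
Let $v_8=3.66\ldots$ denote the volume of a regular ideal octahedron.
Building on work of Miyamoto \cite{Miy} and Perelman, Agol, Storm and
Thurston \cite[Theorem 9.1]{AST} proved that for every closed
incompressible surface $S$ in a closed, orientable hyperbolic $3$-manifold
$M$,
\begin{equation}\label{AST}
\vol M\ge v_8\,\chibar(\kish(M\cut S)).
\end{equation}
\end{para}

Our main result is a converse to this inequality.

\begin{mainThm}\mainstatement\end{mainThm}

\begin{formulaCor}\formulastatement\end{formulaCor}

It was known that the constant $v_8$ in (\ref{AST}) cannot be increased,
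but the examples are special: they are assembled from regular octahedra,
or from truncated tetrahedra which approximate them \cite{Miy, FMP}. For a
general $M$, the existence of any incompressible surface in a finite cover
is due to Agol \cite{Agol}, building on \cite{KM, BW, HW}. Those methods
show that the supremum in Corollary \ref{formula} is positive, but I know
of no earlier determination of it for a general $M$. Theorem \ref{main}
may be applied with $M$ replaced by any of its finite covers. Hence the
constant in (\ref{AST}) cannot be improved by restricting to a
commensurability class, or to manifolds of large injectivity radius.

Theorem \ref{main} will be deduced from the following result, which
transfers a system of surfaces from one manifold to a cover of an
unrelated one.

\begin{transferThm}\transferstatement\end{transferThm}

By Mostow rigidity, incommensurable manifolds have no homeomorphic finite
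covers, so only part of a cover of $N$ can be copied. In Section
\ref{sec:free} we find a free subgroup of $\pi_1(N)$ whose convex core has
very small boundary compared with its volume. A theorem of Bowen
\cite{Bowen} places a slightly distorted finite cover of this core in a
cover of $M$. The use of free groups and fibrations to compare unrelated
manifolds has precedents in \cite{Bowen, BT, LP}. The copied surfaces have
boundary, and in Section \ref{sec:closing} we close them up using the
surfaces of Kahn and Markovic \cite{KM} and a variant of the ``hamster
wheels'' of Kahn and Wright \cite{KW}.

It then remains to put the result in a finite cover of $M$ without adding
much volume. This is the role of the next theorem, proved in Section
\ref{sec:complete}. We write $|Y|$ for the number of vertices of a cube
complex $Y$. For a local isometry $Y\to X$, we write $|\partial Y|$ for the
number of vertices at which the map of links is not surjective.

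\begin{thriftyThm}\thriftystatement\end{thriftyThm}

Theorem \ref{thrifty} should be compared with the canonical completion of
Haglund and Wise \cite{HW}, and with its quantitative use by Hagen and
Patel \cite{HP}. There the size of the cover is bounded by a multiple of
$|Y|$, whereas we need $Y$ to fill almost all of the cover. The models for
our statement are M.~Hall's theorem on graphs, Scott's reflection argument
\cite{Scott}, and the work of Lazarevich, Levit and Minsky on surfaces
\cite{LLM}. The proof is an induction along hyperplanes, in the spirit of
\cite{HWcomb} and \cite{Agol}.

Our results concern closed manifolds only. The surface $S$ will in general
be disconnected, and the proof gives no bound for the degree of $M'$.

\section{Geometric preliminaries}\label{sec:prelim}

We write $N_r(A)$ for the closed $r$-neighborhood of a set $A$, and
$O(\delta)$ for a quantity bounded by a universal multiple of $\delta$.
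Covering spaces may be disconnected unless we say otherwise. To say that a
cover is $d$-sheeted means that it has degree $d$ over every component of
the base.

\begin{para}\label{local}
A path is a {\it $(\lambda,\kappa)$-quasi-geodesic} if each subpath, with
endpoints $x$ and $y$ say, has length at most $\lambda\dist(x,y)+\kappa$. We
use the following local-to-global principle \cite[Chapter 3]{CDP}. Given a
Gromov-hyperbolic geodesic space and constants $\lambda$ and $\kappa$,
there are constants $R\ge k\ge1$ such that a path whose subpaths of length
at most $R$ are $(\lambda,\kappa)$-quasi-geodesics is a
$(k,k)$-quasi-geodesic.

Suppose, then, that $F$ is a length-preserving map from a geodesic space
$Z$ to the given space, and that it takes geodesics of length at most $R$
to $(\lambda,\kappa)$-quasi-geodesics. Then $F$ is a quasi-isometric
embedding with quasi-convex image, with constants independent of $Z$. Two
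points with the same image are at distance at most $k\le R$.
\end{para}

\begin{para}\label{flat}
An immersed surface in a hyperbolic $3$-manifold is {\it $\eta$-flat} if
its principal curvatures are at most $\eta$ in absolute value. We always
take $\eta\le1/2$. A complete, connected $\eta$-flat surface in $\HH^3$ is a
properly embedded plane, and its intrinsic distance is at most twice the
distance in $\HH^3$ \cite{Epstein}. A closed $\eta$-flat surface $\Sigma$ is
therefore $\pi_1$-injective. By the Gauss equation it satisfies
$2\pi\chibar(\Sigma)\ge(1-\eta^2)\area\Sigma$.
\end{para}

\begin{para}\label{patch}
A smooth map from a domain in $\HH^2$ or $\HH^3$ to $\HH^3$ is {\it
$\delta$-rigid} if, on each set of diameter at most $1$, it is within
$\delta$ in the $C^2$ norm of a totally geodesic isometric embedding. We use
the same word for the induced maps of quotients. Such a map takes geodesics
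to curves of speed $1+O(\delta)$ and curvature $O(\delta)$. Hence, for small
$\delta$, a $\delta$-rigid map of a convex domain is a
$(1+O(\delta))$-bi-Lipschitz embedding.

Rigid maps which are defined on overlapping sets, and which nearly agree on
the overlaps, can be {\it patched}: one takes barycenters with respect to a
partition of unity. This operation respects group actions. The result is
$O(\delta)$-rigid when the given maps are $\delta$-rigid and $\delta$-close
and the partition of unity has bounded geometry.
\end{para}

\begin{lemma}\label{acyl}
Let $S$ be a closed embedded $\eta$-flat surface in a closed, orientable
hyperbolic $3$-manifold $M$. Suppose that no non-trivial element of
$\pi_1(M)$ preserves two distinct components of the preimage of $S$ in
$\HH^3$. Then there is a connected cover $M'$ of degree at most $2$ in which
the preimage $S'$ of $S$ is incompressible, and every component of
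$M'\cut S'$ is acylindrical.
\end{lemma}

\begin{proof}
Let $M'$ be the cover defined by the class in $H^1(M;\ZZ_2)$ dual to $S$. Then
$S'$ is null-homologous mod $2$, hence two-sided and orientable. It is
incompressible by \ref{flat}. A properly embedded $\pi_1$-injective annulus
in $M'\cut S'$ lifts to a strip invariant under a non-trivial deck
transformation. This transformation preserves the planes containing the
two edges of the strip, so these planes coincide. The annulus is therefore
homotopic into the boundary, relative to its own boundary.
\end{proof}

\begin{para}\label{cubes}
All cube complexes will be non-positively curved, and distances in them
will be measured in the $1$-skeleton. We refer to \cite{HW} for
terminology. Suppose that $X$ is compact and connected, and that $\pi_1(X)$
is word-hyperbolic. We shall use the following facts.
\begin{enumerate}
\item\label{sep} The quasi-convex subgroups of $\pi_1(X)$ are separable
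\cite{Agol, HW}.
\item\label{hull} The convex hull of a $k$-quasi-convex set of vertices of
$\wt X$ lies within a distance of that set which depends only on $k$ and
$X$ \cite{Haglund, SW}.
\item\label{thick} The union of the closed cubes which meet a convex
subcomplex of $\wt X$ is convex \cite{HW}.
\item\label{gate} Each vertex $x$ of $\wt X$ has a unique nearest vertex
$x'$ in a convex subcomplex $\wt Y$, called its {\it gate}. The hyperplanes
separating $x$ from $x'$ are disjoint from $\wt Y$. If $x$ lies in a convex
subcomplex which meets $\wt Y$, then so does $x'$.
\end{enumerate}
The fundamental group of every closed hyperbolic $3$-manifold is isomorphic
to $\pi_1(X)$ for some such $X$ \cite{KM, BW}.
\end{para}

\section{Completions of convex complexes}\label{sec:complete}

In this section we prove Theorem \ref{thrifty}. Throughout, $X$ is a
compact, connected cube complex with word-hyperbolic fundamental group. The
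letter $c$ denotes constants which depend only on $X$, and which may change
from one occurrence to the next.

\begin{definitions}\label{def:thrifty}
Let $Y$ be compact and let $Y\to X$ be a local isometry. We denote by
$\partial Y$ the set of vertices at which the map of links is not
surjective. A {\it completion} of $Y$ of {\it multiplicity} $d$ is a finite
cover $X'\to X$, together with a subcomplex $Y'\subset X'$ and a $d$-sheeted
covering $Y'\to Y$ which commutes with the maps to $X$. We say that $X$ is
{\it thrifty} if there is a constant $c$ such that every $Y$ has a
completion with $|X'|\le d(|Y|+c|\partial Y|)$.
\end{definitions}

Taking disjoint copies, we can replace $d$ by any multiple. Passing to an
$m$-sheeted cover of $Y$ multiplies both $|Y|$ and $|\partial Y|$ by $m$, so
in seeking a completion we may replace $Y$ by such a cover. In particular,
if some finite cover of $X$ is thrifty then so is $X$.

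\begin{lemma}\label{trivialize}
Let $X_1$ be a connected, locally convex subcomplex of $X$, and let
$Y'\subset X_1'$ be a completion of multiplicity $d$ of a local isometry
$Y\to X_1$. There is a connected finite regular cover $\wh X\to X$ with the
following properties, which persist in all larger regular covers. Let hats
denote fiber products with $\wh X$ over $X$. Then $\wh{X_1'}\to\wh X_1$ is a
trivial covering, and $\wh{Y'}$ is a disjoint union of $d$ copies of $\wh Y$.
\end{lemma}

\begin{proof}
By \ref{cubes}(\ref{sep}) we may choose $\wh X$ so that every component of
$\wh X_1$ covers every component of $X_1'$. Since these components of
$\wh X_1$ are regular covers of $X_1$, the covering $\wh{X_1'}\to\wh X_1$ is
trivial. Each component of $\wh{Y'}\subset\wh{X_1'}$ therefore maps
injectively to $\wh X_1$. This map factors through the $d$-sheeted covering
$\wh{Y'}\to\wh Y$, which must then be trivial as well.
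\end{proof}

\begin{definition}
A hyperplane $A$ of $X$ is {\it clean} if its carrier is an embedded copy of
$A\times[0,1]$, and if there is a bound $\kappa$ for the number of
hyperplanes of $\wt X$ which cross both of two distinct lifts of $A$.
\end{definition}

\begin{lemma}\label{clean}
In some finite cover of $X$, every hyperplane is clean. If every hyperplane
of $X$ is clean, then the same is true of every connected, locally convex
subcomplex of $X$.
\end{lemma}

\begin{proof}
By \ref{cubes}(\ref{sep}) there is a finite cover in which each hyperplane is
two-sided, and in which distinct lifts of any one hyperplane are as far
apart as we please. The carriers are then embedded products. If two convex
subcomplexes of $\wt X$ are far enough apart, then by hyperbolicity the gates
in the first of the vertices of the second form a set of bounded diameter.
A hyperplane which crosses both subcomplexes separates two of these gates.
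This proves the first assertion. The second holds because distinct
hyperplanes of a convex subcomplex of $\wt X$ extend to distinct hyperplanes
of $\wt X$.
\end{proof}

\begin{lemma}\label{closehyp}
Let $A$ be a clean hyperplane of $X$, and suppose that $A$ is thrifty. Let
$Y$ be compact and let $Y\to X$ be a local isometry. After $Y$ has been
replaced by a finite cover of constant degree, $Y\to X$ extends to a local
isometry $Y^+\to X$, where $Y^+\supset Y$ is compact and
\begin{enumerate}
\item $|Y^+|\le|Y|+c|\partial Y|$ and $|\partial Y^+|\le c|\partial Y|$;
\item every hyperplane of $Y^+$ which maps into $A$ is a covering space of
$A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa$ be as in the definition of a clean hyperplane, and let $R$ be an
integer given by \ref{local} for $(1,2\kappa)$-quasi-geodesics in $\wt X$.
Applying \ref{cubes}(\ref{thick}) $R$ times, we extend $Y\to X$ to a local
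isometry $Y^R\to X$. Each component of $Y^R$ has the same fundamental group
as the corresponding component of $Y$, and its universal cover contains the
$R$-neighborhood of $\wt Y$. All the new vertices lie within a bounded
distance of $\partial Y$.

Let $Q_0\times[0,1]\subset Y$ be the union of the carriers of the hyperplanes
which map into $A$, and let $Q\times[0,1]\subset Y^R$ be the union of the
carriers of their extensions. Then $Q\to A$ is a local isometry, and
$Q_0\subset Q$ is a homotopy equivalence. By local convexity,
$\partial Q\times\{0\}\subset\partial Y^R$. Hence $|Q|-|Q_0|$ and
$|\partial Q|$ are at most $c|\partial Y|$.

Since $A$ is thrifty, $Q$ has a completion as in \ref{def:thrifty}. Apply
Lemma \ref{trivialize} to it, and replace $Y$ by $d$ copies of $\wh Y$. We may
then assume that $Q$ itself is embedded in a finite cover $B$ of $A$, with
$|B|\le|Q|+c|\partial Q|$. Set
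$$Z=Y\cup_{Q_0\times[0,1]}(B\times[0,1]).$$
There is a natural map $Z\to X$, and
\begin{equation}\label{Zcount}
|Z|\le|Y|+c|\partial Y|.
\end{equation}
We treat the components of $Z$ separately, and claim:

\begin{claim}\label{Zembeds}
The map $\wt Z\to\wt X$ is injective, and its image is quasi-convex with a
constant depending only on $X$.
\end{claim}

The space $\wt Z$ is a tree of spaces. Its vertex spaces are copies of
universal covers $\wt Y$ of components of $Y$, and copies of the carrier
$\wt A\times[0,1]$. Call the union of a copy of $\wt Y$ with all the carriers
attached to it a {\it star}. Distinct lifts of $Q_0$ to $\wt A$ have disjoint
$R$-neighborhoods, because $Q$ is embedded in $B$. Hence every path of length
at most $R$ in $\wt Z$ lies in a star.

A star maps injectively to $\wt X$, since distinct lifts of the carrier of
$A$ are disjoint. Let $x$ and $y$ be vertices of a star. If they lie in a
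common carrier, they are joined by a geodesic of $\wt X$ in that carrier.
Otherwise, let $x'$ and $y'$ be their gates in $\wt Y$. By
\ref{cubes}(\ref{gate}), the broken geodesic through $x,x',y',y$ lies in the
star, and a hyperplane which it crosses twice must cross two distinct lifts
of $A$. Its length is therefore at most $\dist(x,y)+2\kappa$. Thus geodesics
of $\wt Z$ of length at most $R$ map to $(1,2\kappa)$-quasi-geodesics. By
\ref{local} the image of $\wt Z$ is uniformly quasi-convex. Two points with
the same image lie in a common star, and so are equal. This proves
\ref{Zembeds}.

Let $Y^+$ be the quotient by $\pi_1(Z)$ of the convex hull of $\wt Z$. It
contains $Z$, and by \ref{cubes}(\ref{hull}) it lies within a bounded
distance of $Z$. A path which leaves $Y$ must pass through $\partial Y$.
Hence every vertex of $Y^+-Y$ or of $\partial Y^+$ lies within a bounded
distance of $\partial Y\cup(Z-Y)$. With (\ref{Zcount}), this gives (1).

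A lift of $A$ which crosses the hull of $\wt Z$ must cross the connected
complex $\wt Z$. It is then the core of one of the carriers in $\wt Z$, and so
is entirely contained in $\wt Z$. This gives (2).
\end{proof}

\begin{theorem}\label{thrifty}\thriftystatement\end{theorem}

\begin{proof}
We must show that $X$ is thrifty. By Lemma \ref{clean} we may assume that all
its hyperplanes are clean, and we argue by induction on the number of cubes.
A point is thrifty. Otherwise choose a hyperplane $A$, and set
$X^\flat=X-A\times(0,1)$. This is a locally convex subcomplex with one or two
components. By Lemma \ref{clean} and the induction hypothesis, $A$ and the
components of $X^\flat$ are thrifty.

By conclusion (1) of Lemma \ref{closehyp}, a completion of $Y^+$ satisfying
the required inequality is also such a completion of $Y$, with a larger
constant. We may therefore assume that every hyperplane of $Y$ which maps
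into $A$ covers $A$.

Let $Y^\flat$ be the preimage of $X^\flat$ in $Y$. Then $Y^\flat\to X^\flat$ is
a local isometry, with $|Y^\flat|=|Y|$ and $\partial Y^\flat\subset\partial Y$.
Complete it over each component of $X^\flat$, using a common multiplicity
$d$, and apply Lemma \ref{trivialize}. We obtain a regular cover $\wh X$ of
$X$, and a trivial cover $W$ of the preimage $\wh X^\flat$ of $X^\flat$. The
complex $W$ contains $d$ disjoint copies of $\wh Y^\flat$, and
\begin{equation}\label{Wcount}
|W|\le d\,(|\wh Y|+c|\partial\wh Y|).
\end{equation}
For $i=0,1$, the degree of $W$ is constant over the preimage of the component
of $X^\flat$ which contains $A\times\{i\}$. Call this degree $n_i$.

By a {\it side} we shall mean a component of the preimage of $A\times\{0,1\}$
in $W$. Attach to $W$ the carriers which were removed from the $d$ copies of
$\wh Y$. Each of these carriers covers $A\times[0,1]$, so each of its two ends
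is an entire side. Call the remaining sides {\it free}. A vertex of a free
side either lies outside the copies of $\wh Y$, or belongs to a copy of
$\partial\wh Y$. So by (\ref{Wcount}), the free sides contain at most
$cd|\partial\wh Y|$ vertices.

The sides which are not free contain equally many vertices over
$A\times\{0\}$ and over $A\times\{1\}$. Hence
$|n_0-n_1|\,|\wh A|\le cd|\partial\wh Y|$, where $\wh A$ is the full preimage of
$A$ in $\wh X$. If $n_0\ne n_1$, add to $W$ a further $|n_0-n_1|$ copies of the
part of $\wh X^\flat$ over which the degree is smaller, and regard their sides
as free. This adds at most $|n_0-n_1|\,|\wh X|\le cd|\partial\wh Y|$ vertices.

Now $W$ is a trivial cover of $\wh X^\flat$ of constant degree. For each
component $\wh A_j$ of $\wh A$, the free sides over $\wh A_j\times\{0\}$ and those
over $\wh A_j\times\{1\}$ are copies of $\wh A_j$, and they are equal in number.
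Join them in pairs by copies of $\wh A_j\times[0,1]$. The result is a finite
cover $X'$ of $X$ which contains $d$ disjoint copies of $\wh Y$, and
$|X'|\le d(|\wh Y|+c|\partial\wh Y|)$. It is the required completion, of
multiplicity $d\cdot\deg(\wh X\to X)$.
\end{proof}

\section{Free groups with large convex cores}\label{sec:free}

For a convex cocompact Kleinian group $H$, we denote by $C_H\subset\HH^3$ the
convex hull of its limit set. We denote by $\beta(H)$ the least number of
balls of radius $2$ needed to cover $\partial C_H/H$ in $\HH^3/H$.

\begin{lemma}\label{dichotomy}
There is a constant $a>0$ with the following property. Let $C$ be the convex
hull of a closed set $\Lambda\subset S^2_\infty$, suppose that $C$ has non-empty
interior, and let $x\in\partial C$. Then either
\begin{enumerate}[(i)]
\item $\area(\partial C\cap N_1(x))\ge a$; or
\item some plane through $x$ has points of $\Lambda$ strictly on both sides of
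it, and meets $C$ in a subset of $N_1(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. Then, with $x$ fixed, there are sets $\Lambda_i$ with hulls $C_i$
for which (ii) fails and the areas in (i) tend to $0$. We may assume that the
$\Lambda_i$ converge to a set $\Lambda$. It has at least two points, and the
$C_i$ converge on compact sets to its hull $C$.

If $\Lambda$ has exactly two points, then $C$ is a line through $x$, and the
plane perpendicular to it at $x$ satisfies (ii) for large $i$. Otherwise
$C\cap N_{1/2}(x)$ contains a non-degenerate triangle $\Delta$, which is a limit
of triangles $\Delta_i\subset C_i$. We may assume that support planes for the
$C_i$ at $x$ converge. Choose a point $y\in N_{1/2}(x)$ which lies strictly on
the outer side of the limiting plane, and does not lie in the plane of
$\Delta$. For large $i$, every segment from $y$ to $\Delta_i$ meets
$\partial C_i\cap N_1(x)$. Radial projection to the sphere of directions at
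$y$ is uniformly Lipschitz on these sets, and the projections of the
$\Delta_i$ have areas bounded away from $0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{folner}
Let $N$ be a closed, orientable hyperbolic $3$-manifold, and let $\epsilon>0$.
Then $\pi_1(N)$ has a free, convex cocompact subgroup $H$ with
$\beta(H)<\epsilon\vol(C_H/H)$.
\end{proposition}

\begin{proof}
By \cite{Agol} we may assume that $N$ fibers over the circle. Let $\Pi$ be the
fundamental group of a fiber. Splitting the fiber along a non-separating
curve exhibits $\Pi$ as an HNN extension of a finitely generated group $G$,
with stable letter $\tau$. For integers $p\le q$, let $H_{p,q}$ be the group
generated by the $\tau^jG\tau^{-j}$ with $p\le j\le q$. The union of all the
$H_{p,q}$ is a normal subgroup $\Pi_0$ of $\Pi$, and $\Pi/\Pi_0$ is infinite
cyclic, generated by $\tau$. Set $H_n=H_{1,n}$ and $C_n=C_{H_n}$. Since $H_n$ is
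a finitely generated subgroup of infinite index in $\Pi$, it is free, and by
\cite{ScottSwarup} it is convex cocompact.

\begin{claim}\label{bigvol}
We have $\vol(C_n/H_n)/n\to\infty$.
\end{claim}

Given $V>0$, choose a bounded set $E\subset\HH^3$ of volume $V$ which maps
injectively to the infinite-volume manifold $\HH^3/\Pi$. Since $\Pi_0$ is normal
in $\Pi$, and $\Pi$ is normal in $\pi_1(N)$, the limit set of $\Pi_0$ is the whole
sphere. Hence for some $k$ the hull of the limit set of $H_{-k,k}$ contains
$E$. It follows that $C_n$ contains $\tau^jE$ for $k<j\le n-k$. The union of
these sets maps injectively to $\HH^3/\Pi_0$, so that
$\vol(C_n/H_n)\ge(n-2k)V$. This proves \ref{bigvol}.

It now suffices to show that $\beta(H_n)$ is bounded by a multiple of $n$. The
rank of $H_n$ is so bounded. Since $\partial C_n/H_n$ is a hyperbolic surface in
its path metric, so is the area of this surface.

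Fix $x_0\in\HH^3$. Join it by segments to $\tau x_0$, and to its images under a
finite generating set of $G$. Translate these segments by
$\tau,\ldots,\tau^n$, and take the $H_n$-orbit of the result. This is a
connected graph, whose quotient by $H_n$ has length at most a multiple of $n$.
Let $\mathcal G$ be its image under the nearest-point retraction to $C_n$,
which does not increase lengths. Then $\mathcal G$ is connected, and it
accumulates at every limit point of $H_n$. If $x\in\partial C_n$ satisfies
alternative (ii) of Lemma \ref{dichotomy}, then $\mathcal G$ must cross the
plane in question, and so $\dist(x,\mathcal G)\le1$.

Now choose a maximal subset of $\partial C_n/H_n$ whose points are at mutual
distances greater than $2$. It has at least $\beta(H_n)$ points. The injectivity
radius of $\HH^3/H_n$ is at least that of $N$. Hence each of the points which
satisfies (i) accounts for a definite amount of the area of $\partial C_n/H_n$,
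and these contributions are disjoint. The points which satisfy (ii) lie within
distance $1$ of $\mathcal G/H_n$, and only boundedly many of them lie near any
arc of length $1$. So the number of points of each kind is at most a multiple
of $n$.
\end{proof}

\begin{proposition}\label{bowen}
Let $M=\HH^3/\Gamma$ be a closed, orientable hyperbolic $3$-manifold. Let $H$ be
a free, convex cocompact Kleinian group, and let $r,\delta>0$. Then there are a
finite-index subgroup $H'$ of $H$, a homomorphism $H'\to\Gamma$, and an
equivariant $\delta$-rigid map $\Phi:N_r(C_H)\to\HH^3$.
\end{proposition}

\begin{proof}
Fix a free basis of $H$. The main theorem of \cite{Bowen} asserts that for every
$\delta'>0$ there are a finite-index subgroup $H'$ and a map
$\varphi:H\to{\rm PSL}_2(\mathbb C)$ with the following properties:
$\varphi(H')\subset\Gamma$; $\varphi(h'h)=\varphi(h')\varphi(h)$ for $h'\in H'$
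and $h\in H$; and $\varphi(h)^{-1}\varphi(hs)$ is within $\delta'$ of $s$ for every
$h\in H$ and every basis element $s$.

Choose a bounded open set $U$ whose $H$-translates cover $N_r(C_H)$, and an
$H$-invariant partition of unity subordinate to them. On $hU$ use the isometry
$\varphi(h)h^{-1}$. These isometries are assigned $H'$-equivariantly, and they
agree on overlaps up to an error which tends to $0$ with $\delta'$. For small
$\delta'$, patching them gives $\Phi$.
\end{proof}

\section{Closing up surfaces}\label{sec:closing}

In this section $M$ is a fixed closed, orientable hyperbolic $3$-manifold.

\begin{definition}
Let $\gamma$ be a closed geodesic in $M$ whose complex length is nearly real. Let
$w$ be a unit normal vector at a base point of $\gamma$, and extend it by parallel
transport once around $\gamma$. Let $\alpha$ be a closed curve with a preferred
side on a surface immersed in $M$. We say that the surface {\it follows
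$(\gamma,w)$ along $\alpha$ to within $\eta$} if, in corresponding parametrizations,
the points, the unit tangents and the preferred unit conormals of $\alpha$ are
within $\eta$ of the points of $\gamma$, its unit tangents, and $w$.
\end{definition}

We need the theorem of Kahn and Markovic in the following form.

\begin{theorem}[\cite{KM, KW}]\label{KM}
For every $\eta>0$ there are $\epsilon>0$ and $R_0$ with the following property. Let
$\gamma$ be a closed geodesic in $M$ whose complex length is within $\epsilon$ of a
real number $R\ge R_0$, and let $w$ be a unit normal vector to $\gamma$. Then some
closed, orientable, $\eta$-flat immersed surface in $M$ follows $(\gamma,w)$ to
within $\eta$ along a simple closed curve.
\end{theorem}

We indicate how this formulation is read from \cite{KW}; see also \cite{LM}. The
feet of the good pants having $\gamma$ as a cuff are equidistributed in its unit
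normal bundle \cite[Section 3]{KW}, so one of them lies as close to the field $w$
as we please. Since $M$ is closed, the set of all oriented good pants can be
matched to form a closed good assembly \cite[Section 5]{KW}. By
\cite[Theorem 2.2 and Appendix A]{KW}, such an assembly is related to a Fuchsian
one by an equivariant map on the frames along the cuffs. The distortion of this
map on balls of any fixed radius tends to $0$ with $\epsilon$, and it takes the
conormal of each cuff nearly to the parallel field through the foot. Every point
of the Fuchsian surface is within distance $1$ of a cuff, so patching as in
\ref{patch} gives the surface of Theorem \ref{KM}.

\begin{proposition}\label{closing}
For every $\eta>0$ there are $\delta>0$ and $r_1>0$ with the following property. Let
$P$ be a compact, locally convex subsurface of a complete, orientable hyperbolic
surface, and suppose that the inclusion is a homotopy equivalence. Suppose that
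$\partial P$ is of class $C^{1,1}$, that its geodesic curvature is within $\delta$
of $1$, and that each of its components has length at least $1/\delta$. Let
$f:N_5(P)\to M$ be a $\delta$-rigid immersion. Then there is an $\eta$-flat immersion
in $M$ of a closed surface $\Sigma$ such that
\begin{enumerate}
\item $\Sigma$ contains four disjoint $\pi_1$-injective copies of $P$, on each of
which the immersion agrees with $f$; and
\item every point of $\Sigma$ is within distance $r_1$ of one of these copies.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\eta'$ much smaller than $\eta$, and let $\epsilon$ and $R_0$ be given by
Theorem \ref{KM} for $\eta'$. Choose $\delta$ much smaller than $\epsilon$ and $\eta'$.
The frame flow of $M$ is mixing, so we may choose $\rho\ge R_0$, with
$e^{-\rho/2}\le\delta$, for which the following holds.

\begin{claim}\label{connect}
Any two orthonormal frames of $M$ are within $\delta$ of the initial and terminal
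frames of a trajectory of the frame flow of length $\rho$.
\end{claim}

We first replace the long boundary curves of $P$ by curves of bounded length.
Divide each component of $\partial P$ into arcs whose lengths are within $\delta$ of
$1$. At a point of division $x_j$, let $\nu_j$ be the outward normal and $t_j$ the
unit tangent to $\partial P$. Let $\ell_j$ be the segment of length $\rho/2$ which
leaves $x_j$ in the direction $\nu_j$, and let $\sigma_j$ be the line perpendicular to
$\ell_j$ at its far end.

In the upper half-plane, two consecutive frames differ by $O(\delta)$ from the
downward frames at $i$ and $1+i$. For these two frames, $\sigma_j$ and $\sigma_{j+1}$
are semicircles of radius $e^{-\rho/2}$ about $0$ and $1$, and their common
perpendicular is close to the semicircle from $0$ to $1$. In general, therefore,
the common perpendicular is disjoint from $P$ and has length $\rho+O(\delta)$.

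Let $W_0$ be obtained from $P$ by adding, for each $j$, the region bounded by the arc
$x_jx_{j+1}$, the segments $\ell_j$ and $\ell_{j+1}$, short arcs of $\sigma_j$ and
$\sigma_{j+1}$, and the common perpendicular. Let $W$ be the double of $W_0$ along
its sides in the lines $\sigma_j$. Then $W$ is a compact hyperbolic surface with
geodesic boundary, containing two $\pi_1$-injective copies of $P$. The double of
$\ell_j$ is a segment of length $\rho$, which we call a {\it rung}. Outside the
$3$-neighborhood of the copies of $P$, the surface $W$ consists of disjoint thin
strips along the rungs.

By \ref{connect} there is a geodesic arc of length $\rho$ in $M$, carrying a parallel
normal field, which begins within $O(\delta)$ of the image under $f$ of $(\nu_j,t_j)$
and ends within $O(\delta)$ of the image of $(-\nu_j,t_j)$. Map the strip along the
$j$th rung isometrically to the totally geodesic strip spanned by this arc and
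this field. Map the $5$-neighborhood of each copy of $P$ by $f$. These maps agree to
within $O(\delta)$ where both are defined. Patching gives an $O(\delta)$-rigid
immersion $W\to M$ which agrees with $f$ on both copies of $P$.

\begin{claim}\label{cuffs}
Along each boundary curve, with its outward side preferred, $W$ follows some pair
$(\gamma,v)$ to within $O(\delta)$. The complex length of $\gamma$ is $2\rho+O(\delta)$.
\end{claim}

Indeed, a boundary curve of $W$ is homotopic to the loop made of two consecutive
rungs and two arcs of length nearly $1$. Let $a$ be the diagonal matrix with entries
$e^{\rho/2}$ and $e^{-\rho/2}$. The holonomy of the loop in $M$ is conjugate to
$au_1au_2$, where the $u_i$ are within $O(\delta)$ of fixed real matrices whose upper
left entries are $\pm1$. These matrices describe the passage from the upward frame
at one of the points $i$, $1+i$ to the downward frame at the other. The trace is
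therefore $\pm e^\rho(1+O(\delta))$, which gives the complex length. Except in two
regions of bounded size, the boundary curve lies in the totally geodesic strips.
Its distance from $\gamma$ is $O(\delta)$ in those two regions, and decays
exponentially away from them. Hence the conormal differs by $O(\delta)$ from a
parallel field along the whole of $\gamma$. This proves \ref{cuffs}.

Only finitely many closed geodesics $\gamma$ of $M$ can occur in \ref{cuffs}. For each
of them choose a finite $\eta'$-dense set of unit normals $w$ at a base point. For
each such $w$ fix a surface given by Theorem \ref{KM}. After passing to a finite cover
of this surface \cite{Scott}, we may assume that its distinguished curve has an
embedded collar of width $2$ on each side. Let $\Sigma_w$ be the result of splitting
the surface along that curve. It has a boundary curve $\partial_+\Sigma_w$ whose inward
conormal is close to $w$, and a boundary curve $\partial_-\Sigma_w$ whose outward
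conormal is close to $w$. These finitely many surfaces do not depend on $P$.

Now take two copies of $W$. Consider a boundary curve $\alpha$ of $W$, and let
$(\gamma,v)$ be as in \ref{cuffs}. Choose normals $w_0,\ldots,w_m$ from our finite set so
that $w_0$ is within $\eta'$ of $v$, $w_m$ is within $\eta'$ of $-v$, consecutive ones are
within $O(\eta')$ of each other, and $m\le10/\eta'$. Make the following gluings:
\begin{itemize}
\item the first copy of $\alpha$ to $\partial_+\Sigma_{w_0}$;
\item $\partial_-\Sigma_{w_i}$ to $\partial_+\Sigma_{w_{i+1}}$, for $0\le i<m$;
\item $\partial_-\Sigma_{w_m}$ to the second copy of $\alpha$.
\end{itemize}
In each gluing the outward conormal of one piece is within $O(\eta')$ of the inward
conormal of the other. Both pieces are $O(\eta')$-flat. So a collar in the piece
$\Sigma_{w_i}$ is a graph, of $C^2$ norm $O(\eta')$, over a prolongation of its neighbor,
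and we may interpolate between the two within that collar. This does not alter the
immersion of $W$.

Do this for every $\alpha$, using new copies of the $\Sigma_w$ each time, and discard
any components which do not meet a copy of $W$. We obtain a closed $O(\eta')$-flat
surface $\Sigma$, which is $\eta$-flat if $\eta'$ was chosen small enough. The gluing
curves are homotopically non-trivial in $M$, so the copies of $W$ are $\pi_1$-injective
in $\Sigma$. This gives (1). Conclusion (2) holds with a constant $r_1$ determined by
$\rho$, $\eta'$, and the diameters of the components of the $\Sigma_w$.
\end{proof}

\section{Kishkes and volume}\label{sec:volume}

\begin{lemma}\label{star}
For every $b>0$ there is a constant $\kappa$ with the following property. Let
$C\subset\HH^3$ be closed and convex, and let $\calp$ be a family of planes which meet
$C$ and are at mutual distances at least $b$. For $L\in\calp$ set $Q_L=L\cap N_1(C)$.
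For $x\in L$, let $x'$ be the point of $Q_L$ nearest to $x$; and for $x\in N_1(C)$, set
$x'=x$. If $x$ and $y$ belong to $N_1(C)\cup\bigcup\calp$ and do not lie on the same
plane of $\calp$, then
$$\dist(x,x')+\dist(x',y')+\dist(y',y)\le\dist(x,y)+\kappa.$$
\end{lemma}

\begin{proof}
Let $p$ be the nearest-point retraction to $C$. In this proof, ``bounded'' means
bounded by a universal constant. Let $x\in L$, and choose $z\in L\cap C$. The segment
$[x,z]\subset L$ enters $N_1(C)$ at a bounded distance from $p(x)$. Hence $\dist(x,x')$
exceeds $\dist(x,C)$ by a bounded amount, and it follows that $\dist(x',p(x))$ is
bounded. The same applies to $y$.

If $\dist(p(x),p(y))$ is large, then the segment $[x,y]$ passes within a bounded
distance of $p(x)$ and then of $p(y)$, and the assertion follows. Otherwise
$\dist(x',y')$ is bounded. In this case the excess of the left-hand side over
$\dist(x,y)$ is, up to a bounded error, twice the length $t$ for which $[x',x]$ and
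$[y',y]$ stay boundedly close. If $x$ or $y$ lies in $N_1(C)$, then $t=0$. If not, the
two segments lie in distinct planes of $\calp$ and come within $O(e^{-t/2})$ of each
other. So $t$ is bounded in terms of $b$.
\end{proof}

\begin{theorem}\label{transfer}\transferstatement\end{theorem}

\begin{proof}
Write $M=\HH^3/\Gamma$. Fix a compact cube complex $X$ with $\pi_1(X)=\Gamma$, and a
$\Gamma$-equivariant quasi-isometry $j$ from the vertex set of $\wt X$ to $\HH^3$. The
planes in $\HH^3$ which cover $T$ are at mutual distances at least some $b>0$. We
choose constants in the following order.
\begin{itemize}
\item Let $\eta$ be small compared with $\epsilon$.
\item Let $\delta$ and $r_1$ be given by Proposition \ref{closing}. We may suppose
$\delta$ so small that $\delta$-rigid maps of convex sets are $2$-bi-Lipschitz, and change
areas and volumes by factors between $1-\eta$ and $1+\eta$.
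\item Let $\kappa$ be given by Lemma \ref{star}, and let $R$ be given by \ref{local} for
$(4,2\kappa)$-quasi-geodesics in $\HH^3$.
\item Let $D>2R$ be so large that $\tanh D$ and $\coth D$ are within $\delta$ of $1$, and
that $\min(2\pi,s)\sinh D\ge1/\delta$, where $s$ is the length of a shortest closed
geodesic in $N$.
\end{itemize}
From now on, a quantity is called {\it bounded} if it has a bound depending only on
the choices made so far.

Let $H\le\pi_1(N)$ be a free, convex cocompact subgroup for which
$\beta(H)/\vol(C_H/H)$ is very small. It exists by Proposition \ref{folner}. Set $C=C_H$.
Proposition \ref{bowen} gives a finite-index subgroup $H'$ and an equivariant
$\delta$-rigid map $\Phi:N_{D+7}(C)\to\HH^3$. Set $V=\vol(C/H')$. We write $o(V)$ for any
quantity which is at most a bounded multiple of $[H:H']\,\beta(H)$ in absolute value.
By the choice of $H$, we can make $o(V)/V$ as small as we like. Note that
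$\partial C/H'$ is covered by $o(V)$ balls of radius $2$.

Let $\calp$ be the family of those planes covering $T$ which meet $C$. For $L\in\calp$,
set $Q_L=L\cap N_1(C)$, and let $P_L$ be the $D$-neighborhood of $Q_L$ in $L$. Let $Q$ and
$P$ be the quotients by $H'$ of the unions of the $Q_L$ and of the $P_L$. These are
compact surfaces. Consider the tiling of $\HH^3$ by translates of a fundamental
polyhedron for $N$. Modulo $H'$, only $o(V)$ tiles meet $\partial C$. Counting the tiles
contained in $C$, we find that
\begin{equation}\label{areaQ}
\area Q\ge\frac{2\pi\chibar(T)}{\vol N}\,V-o(V).
\end{equation}

Since $\partial P$ is the curve at distance $D$ from a convex set, its curvature lies
between $\tanh D$ and $\coth D$, and each of its components has length at least
$1/\delta$. So Proposition \ref{closing} applies to $P$ and to the immersion induced by
$\Phi$. It gives a closed $\eta$-flat surface $\Sigma$ containing four copies of $P$. To
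each of the four copies of $Q$ in $\Sigma$ attach a copy of $N_1(C)/H'$, which we call a
{\it core}. Let $Z$ be a component of the resulting space, and let $m\le4$ be the number
of cores which it contains. We replace $\Sigma$ by $\Sigma\cap Z$. There is a map
$F:Z\to M$, given by $\Phi$ on the cores and by the immersion on $\Sigma$. We give $Z$ the
path metric induced by $F$, and set $K=\pi_1(Z)$.

The universal cover $\wt Z$ is a tree of spaces. Its vertex spaces are copies of
$N_1(C)$, which we again call cores, and universal covers of components of $\Sigma$,
which we call {\it sheets}. Its edge spaces are copies of the sets $Q_L$.

\begin{claim}\label{Fembeds}
The lift $\wt F:\wt Z\to\HH^3$ is injective. It is a quasi-isometric embedding with
quasi-convex image, and the constants are bounded.
\end{claim}

To prove this, consider a geodesic in $\wt Z$ of length at most $R$, with endpoints $x$
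and $y$. If it lies in a sheet, then by \ref{flat} its length is at most
$2\dist(\wt Fx,\wt Fy)$. Otherwise it meets a core. Since $D>2R$, it then lies in a copy
of $N_1(C)\cup\bigcup_LP_L$. This is a subset of $\HH^3$, on which $\wt F$ agrees with
$\Phi$ up to an element of $\Gamma$. By Lemma \ref{star}, or by the convexity of $P_L$ if
$x$ and $y$ lie on the same plane $L$, the two points are joined in this set by a path
of hyperbolic length at most $\dist_{\HH^3}(x,y)+\kappa$. As $\Phi$ is $2$-bi-Lipschitz, our
geodesic has length at most $4\dist(\wt Fx,\wt Fy)+2\kappa$. In both cases
$\wt Fx=\wt Fy$ only if $x=y$, because $\wt F$ is injective on each sheet and $\Phi$ is
injective. Now \ref{Fembeds} follows from \ref{local}.

We may therefore regard $K$ as a subgroup of $\Gamma$, and $\wt Z$ as a subset of $\HH^3$.
Let $\wh C$ be the closed convex hull of $\wt Z$. It lies within a bounded distance of
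$\wt Z$. Choose $r_0$ so that the image of $j$ is $r_0$-dense. Let $\wt Y$ be the convex
hull in $\wt X$ of the set of vertices which $j$ maps into $N_{r_0}(\wh C)$, and set
$Y=\wt Y/K$. Then $Y$ is compact and $Y\to X$ is a local isometry. By
\ref{cubes}(\ref{hull}) and conclusion (2) of Proposition \ref{closing}, $j$ maps the
vertices of $\wt Y$ within a bounded distance of the union of the cores.

The boundaries of the $m$ cores in $\HH^3/K$ are covered by $o(V)$ balls of bounded
radius. So only $o(V)$ vertices of $\wt X/K$ are mapped within a bounded distance of
those boundaries. These include all vertices of $Y$ which are not mapped into a core,
and all vertices of $\partial Y$. The cores have total volume at most $(1+\eta)mV+o(V)$.
Counting tiles as before, this time with a fundamental polyhedron for $M$, we obtain
$$|Y|\le\frac{|X|}{\vol M}\,(1+\eta)\,mV+o(V),\qquad|\partial Y|=o(V).$$

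Apply Theorem \ref{thrifty} to $Y\to X$. It gives a finite cover $X'$ of $X$ containing a
$d$-sheeted cover $Y'$ of $Y$. Let $M'$ be the corresponding cover of $M$, which for the
moment may be disconnected. Its degree is $|X'|/|X|$, so
\begin{equation}\label{volM}
\vol M'\le d\,\big((1+\eta)\,mV+o(V)\big).
\end{equation}

Let $\Omega$ be the finite $\Gamma$-set which defines these covers. Thus $X'$ and $M'$ are
the quotients of $\wt X\times\Omega$ and $\HH^3\times\Omega$ by $\Gamma$. Since $Y'$ is
embedded in $X'$, it is a union of components of the fiber product of $Y$ with $X'$. So
it is the quotient by $K$ of $\wt Y\times\Omega_0$, for some $K$-invariant set
$\Omega_0\subset\Omega$ with $d$ elements. To say that it is embedded is to say that any
$g\in\Gamma$ for which $g\Omega_0$ meets $\Omega_0$ and $g\wt Y$ meets $\wt Y$ belongs to $K$.
If $g\wh C$ meets $\wh C$, then $g\wt Y$ meets $\wt Y$ by the choice of $r_0$. Hence:

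\begin{claim}\label{precise}
If $g\in\Gamma$, if $g\Omega_0$ meets $\Omega_0$, and if $g\wh C$ meets $\wh C$, then $g\in K$.
\end{claim}

It follows from \ref{Fembeds} and \ref{precise} that $(\wt Z\times\Omega_0)/K$ is embedded in
$M'$. The sheets therefore give a closed, embedded, $\eta$-flat surface $S\subset M'$ which is
a $d$-sheeted cover of $\Sigma$. By \ref{flat} and (\ref{areaQ}),
\begin{equation}\label{chiS}
\chibar(S)\ge d\,\Big((1-\eta^2)(1-\eta)\,\frac{\chibar(T)}{\vol N}\,mV-o(V)\Big).
\end{equation}

Next we check the hypothesis of Lemma \ref{acyl} in each component of $M'$. The fundamental
group of a component is the stabilizer of a point $\omega\in\Omega$. The lifts of $S$ to its
universal cover are the sets $g^{-1}\Pi$, where $\Pi$ is a sheet and $g\omega\in\Omega_0$.
Suppose that an element $h\ne1$ fixes $\omega$ and preserves two distinct lifts $g_1^{-1}\Pi_1$
and $g_2^{-1}\Pi_2$. The axis of $h$ lies in both $g_1^{-1}\wh C$ and $g_2^{-1}\wh C$, so
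$g_2g_1^{-1}\in K$ by \ref{precise}. After conjugating, we may thus assume that $g_1=g_2=1$ and
$\omega\in\Omega_0$. A second application of \ref{precise} shows that $h\in K$.

Now $h$ fixes two distinct sheet vertices of the tree underlying $\wt Z$, and hence the path
between them. In particular it fixes a core and two distinct edges at that core. So some
non-trivial element of $H'$ preserves two distinct planes of $\calp$. This is impossible, since
such an element would fix their common perpendicular pointwise.

If $\eta$ is small enough and $H$ is suitably chosen, then (\ref{volM}) and (\ref{chiS}) give
$$\frac{\chibar(S)}{\vol M'}\ge(1-\epsilon)\frac{\chibar(T)}{\vol N}.$$
The same inequality holds for at least one component of $M'$ and the part of $S$ which it
contains. Apply Lemma \ref{acyl} to that component. Passing to a double cover does not change the
ratio, and the proof is complete.
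\end{proof}

\begin{theorem}\label{main}\mainstatement\end{theorem}

\begin{proof}
We may assume that $\epsilon<1$. According to \cite{FMP}, for every $g\ge2$ there is a compact,
orientable hyperbolic $3$-manifold $B_g$ whose boundary is a totally geodesic surface of genus
$g$, and which is made of $g$ regular truncated tetrahedra. A truncated tetrahedron has volume at
most $v_8$ \cite{Ushijima}.Let $N$ be the double of $B_g$, and let $T=\partial B_g\subset N$. Then $\chibar(T)=2g-2$ and
$\vol N\le2gv_8$. Choose $g\ge2/\epsilon$, so that
$v_8\,\chibar(T)/\vol N\ge1-\epsilon/2$. Theorem \ref{transfer}, applied with $\epsilon/2$ in place of
$\epsilon$, gives a cover $M'$ and a surface $S$ with
$$v_8\,\chibar(S)\ge(1-\epsilon/2)^2\vol M'\ge(1-\epsilon)\vol M'.$$
Every component of $M'\cut S$ is acylindrical, so $\chibar(\kish(M'\cut S))=\chibar(S)$.
\end{proof}

\begin{corollary}\label{formula}\formulastatement\end{corollary}

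\begin{proof}
We have $\vol M'=\deg(M'\to M)\vol M$. By (\ref{AST}), applied to $M'$, the right-hand side of the
asserted equality is at most $\vol M$. By Theorem \ref{main} it is at least $(1-\epsilon)\vol M$ for
every $\epsilon>0$.
\end{proof}

\end{document}
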